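# Optimal Acceleration of First-order Methods for Regularized Markov Decision Processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** First-order and primal-dual methods for a discounted Markov decision process access the transition matrix through products with vectors. Value iteration needs about $H=1/(1-\gamma)$ products, and this is known to be optimal for methods whose iterates stay in a linear span. We determine the number of products needed by arbitrary randomized algorithms. It is $\sqrt H$ up to logarithmic factors, both without regularization and with entropy regularization at any temperature $\tau\le1$. The main result is an unconditional lower bound, which holds in exact arithmetic and allows samples from a generative model. It is matched by an algorithm that reaches high accuracy with $\widetilde O(\sqrt H)$ products. The two bounds also give the optimal trade-off between the number of products and the number of adaptive rounds.

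## 1. Introduction

### 1.1. Setup

Let $(S,A,P,r,\gamma)$ be a discounted Markov decision process (MDP) with finite state and action sets and rewards in $[0,1]$. Put $N=|S||A|$ and $H=1/(1-\gamma)$. We store the transitions as an $N\times|S|$ matrix $P$ whose row $P_{sa}$ is the law of the next state.

At temperature $\tau\ge0$, the value $v_\pi$ of a policy $\pi$ is the expected discounted sum of $r_{sa}-\tau\,\mathrm{KL}(\pi_s\|\mathrm{unif})$. This is the usual entropy regularized value minus the constant $\tau H\log|A|$, so optimal policies and suboptimality gaps are unaffected. For $Q\in\mathbb R^N$, define

$$
\operatorname{smax}(Q)_s=\max_{\pi_s}\Big\{\sum_a\pi_{sa}Q_{sa}-\tau\,\mathrm{KL}(\pi_s\|\mathrm{unif})\Big\}.\tag{1.1}
$$

This map is monotone, commutes with adding constants, and sends $0$ to $0$. The optimal value $v^*$ is the fixed point of $v\mapsto\operatorname{smax}(r+\gamma Pv)$ [10], and $0\le v^*\le H$.

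### 1.2. Primal-dual formulation

Li, Yu, Ying and Dhillon [19] study the saddle-point problem

$$
\min_v\max_u\ \frac\alpha2\|v\|_2^2+\sum_{s,a}u_{sa}\big(r_{sa}+\gamma P_{sa}v-v_s\big)-\tau\sum_{s,a}u_{sa}\log\frac{u_{sa}}{\sum_{a'}u_{sa'}}.
$$

They prove that natural gradient ascent descent converges in continuous time, and they speed it up in experiments by changing the metric. It is then natural to ask how much acceleration is possible at all.

The gradient of this objective involves $P$ only through $Pv$ and $P^{\mathsf T}u$. We therefore count these products and leave everything else unrestricted.

**Definition 1.1.** An *oracle call* submits $x\in\mathbb R^{|S|}$ and $y\in\mathbb R^N$ and receives $Px$ and $P^{\mathsf T}y$ exactly. An *algorithm* knows $S,A,r,\gamma,\tau$, may be randomized, and may compute anything between calls. It has *budget* $B$ and $T$ *rounds* if it makes at most $B$ calls in at most $T$ batches. The calls of a batch are chosen before any of them is answered.

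The definition covers the methods of [19] with any metric computed from the iterates. It also covers extragradient methods and value iteration with momentum, anchoring or Anderson mixing.

### 1.3. Contributions

For $\tau\le1$, we show that the optimal number of oracle calls is

$$
\widetilde\Theta\big((1-\gamma)^{-1/2}\big).
$$

- **Lower bound (Theorem 2.1).** To reach even the accuracy $H/4$, every algorithm needs $(T+1)B=\widetilde\Omega(H)$. This remains true if it also receives $B$ independent samples from each row of $P$. Since we may assume $T\le B$, this gives $B=\Omega(\sqrt H/\log^{5/2}H)$. To our knowledge, it is the first lower bound polynomial in $H$ for randomized algorithms with exact products.
- **Matching algorithm (Theorem 3.1).** For every $h\in[1,H]$, one round of $\widetilde O(h)$ calls followed by $\widetilde O(H/h)$ further calls solves any MDP to high accuracy. The choice $h=\sqrt H$ gives the optimal total. Larger $h$ gives the optimal number of rounds for a budget of $\widetilde O(h)$, up to logarithmic factors.

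### 1.4. Related work

Goyal and Grand-Clément [11] obtain a $\sqrt H$ rate for evaluating a policy whose chain is reversible. For general MDPs they show that value iteration is optimal among methods whose iterates lie in the span of earlier iterates and their Bellman images; see also [17]. Our algorithm queries random vectors outside that span. Natural policy gradient uses $\widetilde O(H)$ policy evaluations [5], and stochastic primal-dual methods are analyzed in [15, 24].

With samples alone, constant relative accuracy takes $\widetilde\Theta(H)$ samples per row [2, 18, 26]. The closest algorithmic work is by Jin, Karmarkar, Sidford and Wang [13, 14]. They combine $\widetilde O(H/h)$ exact products with $\widetilde O(h^2)$ samples per row, which balances at $H^{2/3}$. We take from them the clipped update, the reduction to a shorter horizon, and the reuse of samples across subproblems. We reduce $h^2$ to $h$, remove the need for a generative model, and prove that the result is optimal.

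Lower bounds for matrix-vector products are known for deterministic algorithms in matrix games [16] and in packing and covering programs [7]. Randomized lower bounds for linear regression use rotation invariance [4], which stochastic matrices lack. Chen and Wang [6] prove lower bounds for MDPs in which the algorithm reads individual entries.

Our lower bound combines three older ideas: pointer chasing [21], encryption by parities of a few cells of large random tables [3, 20], and the polynomial fingerprints of space-bounded interactive proofs [9]. The algorithm also uses the total variance argument of [2, 23], dyadic estimators as in [8, 25], sampling from linear sketches in the spirit of [1, 12], and random rounding as in [22]. We prove the versions that we need.

### 1.5. Notations

We write $[n]=\{1,\dots,n\}$. The norm $\|\cdot\|$ is the sup norm and $\|\cdot\|_F$ is the Frobenius norm. Inequalities and scalar functions act entrywise, and a scalar added to a vector is added to each entry. The symbols $\widetilde O,\widetilde\Omega,\widetilde\Theta$ hide factors polylogarithmic in $N$, $H$, $1/\epsilon$ and $1/\delta$, where $\epsilon$ is the accuracy and $\delta$ the failure probability.

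### 1.6. Contents

Section 2 presents the lower bound and Section 3 the algorithm. Section 4 discusses the scope of the results. The lemmas are proved in Section 5.

## 2. A lower bound for all first-order methods

### 2.1. Formulation

**Theorem 2.1.** *There is an absolute constant $c>0$ with the following property. Let $H\ge1/c$ and $\tau\ge0$, and let the integers $T\ge0$ and $B\ge1$ satisfy*

$$
(T+1)B\le\frac{cH}{(1+\tau\log^2H)\log^3H}.\tag{2.1}
$$

*Then there are $S$, $A$ and $r\in\{0,1\}^N$, with $|S|\le H^{11}$ and $\log|A|=O(\log^2H)$, for which the following holds. Consider any algorithm with budget $B$ and $T$ rounds that also receives $B$ independent samples from each row of $P$. For some $P$, with probability at least $9/10$, its outputs $\hat v$ and $\hat\pi$ satisfy both*

$$
\|\hat v-v^*\|>H/4\qquad\text{and}\qquad\|v_{\hat\pi}-v^*\|>H/4 .
$$

The hard MDP is a sequence of stages. Each stage stores a secret key, encrypted under the key of the stage below and spread over $k\times k$ tables of transition probabilities. One call decrypts a stage whose lower key is known. Without that key, about $k$ calls are needed. Crossing a stage takes about $k$ steps, so the horizon has room for about $H/k$ stages.

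The difficulty is that a Markov state must remember a key in order to use it. If the hidden rows were indexed by keys, one product would try all keys at once. Our states therefore remember only a short fingerprint of the key, which is refreshed after each use.

### 2.2. The hard instances

Set

$$
R=T+1,\quad k=\lceil72B\log H\rceil,\quad J=\lceil10\log_2H\rceil,\quad C=\lceil4Jk\log(40R)\rceil,
$$

and choose a prime $p\in[H^2,4H^2]$. A *key* is a list $\xi=(\xi_1,\dots,\xi_J)$ of cells $\xi_j\in[k]\times[k]$. Each cell has a row and a column. The action set $A$ consists of the pairs $(\xi,b)$, where $\xi$ is a key and $b\in\{\pm1\}^J$. We say that this action *names* $\xi$.

Put $L=2+R(3C+1)$. Then $L=O(RB\log^3H)$ and $\log|A|=O(\log^2H)$. For small enough $c$, condition (2.1) gives

$$
20L(1+\tau\log|A|)\le H.\tag{2.2}
$$

In particular $k<H$, so we may identify the cells with distinct elements of $\mathbb F_p$. Associate with $\xi$ the polynomial $\xi(t)=\sum_j\xi_jt^{j-1}$.

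A *fingerprint* is a pair $\omega=(t,z)\in\mathbb F_p^2$, and $\xi$ *matches* it if $\xi(t)=z$. A *random fingerprint of $\xi$* is $(t,\xi(t))$ with $t$ uniform. Any given key other than $\xi$ matches it with probability at most $J/p$.

**Hidden data.** Draw independent uniform keys $\xi^0,\dots,\xi^R$. A *check* in stage $\ell\in[R]$ is a tuple $g=(\ell,\omega,\omega',n)$, where $\omega,\omega'$ are fingerprints and $n\in[C]$. There are $RCp^4\le5H^9$ checks. Let $\sigma_g=1$ if $\xi^\ell$ matches $\omega$, and $\sigma_g=-1$ otherwise.

Independently for each check, draw tables $X_{g,1},\dots,X_{g,J}\in\{\pm1\}^{k\times k}$ uniformly subject to

$$
\prod_{j=1}^JX_{g,j}\big(\xi^{\ell-1}_j\big)=\sigma_g.\tag{2.3}
$$

Let the $Z_{g,j}$ be independent $k\times k$ standard Gaussian matrices, and put

$$
Y_{g,j}=\Big(1-\frac1H\Big)X_{g,j}+\frac{Z_{g,j}}{Hk}.\tag{2.4}
$$

The noise limits what an exact real answer can reveal. Call the draw *valid* if every entry of every $Z_{g,j}$ is at most $k$ in absolute value. In that case all entries of $Y_{g,j}$ lie in $[-1,1]$.

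**States and transitions.** There are two absorbing states, *win* and *lose*. The reward is $1$ at *win* and $0$ elsewhere. At the other states, any action not permitted below leads to *lose*.

1. At the *start state* $s^\circ$, the agent names any key and moves to $[R,\omega]$, where $\omega$ is a random fingerprint of that key.
2. At a *claim state* $[\ell,\omega]$ with $\ell\ge1$, the agent names any key and moves to the check $(\ell,\omega,\omega',C)$, where $\omega'$ is a random fingerprint of that key. The state $[0,\omega]$ leads to *win* if $\xi^0$ matches $\omega$, and to *lose* otherwise.
3. At a check $g=(\ell,\omega,\omega',n)$, the agent chooses $(\xi,b)$ such that $\xi$ matches $\omega'$ and $\prod_jb_j=1$. With probability $1/2$ it commits to $\xi$, as defined below. Otherwise $j\in[J]$ is drawn uniformly, and the agent moves to the *test state* $(g,j,i,b_j)$, where $i$ is the row of $\xi_j$.
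4. A test state $(g,j,i,b_j)$ has one permitted action, fixed in advance. For each $i'\in[k]$, it leads to the *veto state* $(g,j,i')$ with probability
$$
\frac{1-b_jY_{g,j}(i,i')}{2k}.\tag{2.5}
$$
The remaining probability goes to the veto state $(g,j,0)$.
5. At a veto state $(g,j,i')$, the agent names a key $\xi$ that matches $\omega'$ and whose $j$-th cell is not in column $i'$. It then commits to $\xi$.

To *commit* to $\xi$ is to move to $(\ell,\omega,\omega'',n-1)$, where $\omega''$ is a random fingerprint of $\xi$. The tuple $(\ell,\omega,\omega'',0)$ stands for the claim state $[\ell-1,\omega'']$.

Every trajectory is absorbed within $L$ steps, and $|S|\le H^{11}$. Apart from $\xi^0$, the hidden data enter $P$ only through (2.5).

Call $[\ell,\omega]$ *true* if $\xi^\ell$ matches $\omega$, and *false* otherwise. The first lemma shows that solving the MDP reveals the top key.

**Lemma 2.2.** *For a valid draw, $v^*\ge0.9H$ at $s^\circ$ and at every true claim state, and $v^*\le H/20$ at every false claim state. A policy with $v_\pi(s^\circ)\ge v^*(s^\circ)-H/4$ names $\xi^R$ at $s^\circ$ with probability greater than $1/2$.*

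### 2.3. What the oracle reveals

The next lemma concerns a single table, without the constraint (2.3).

**Lemma 2.3.** *Let $X\in\{\pm1\}^{k\times k}$ be uniform, and let $Y$ be formed from it as in (2.4). An observer receives a random message whose law depends on $Y$ and which has at most $(k+1)^{2kB}$ possible values. It then reads at most $2kB$ linear functionals of $Y$, chosen adaptively and with independent randomness. Let $m$ be the conditional mean of $X$ given these observations. With probability at least $1-2e^{-k}$,*

$$
\|m\|_F^2\le18kB\log H.
$$

By the choice of $k$, the entries of $m$ then have average absolute value at most $1/2$. The parity of $J$ random cells therefore has average bias at most $2^{-J}$, which is small enough for a union bound over all checks.

We may run an algorithm on invalid draws too. Products are computed from (2.5), samples use $Y$ clipped to $[-1,1]$, and the algorithm is stopped if it would exceed its limits.

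**Lemma 2.4.** *An algorithm as in Theorem 2.1, even if it is told $\xi^0$, guesses $\xi^R$ with probability at most $6/H$.*

*Proof of Theorem 2.1.* Suppose the draw is valid. If $\|\hat v-v^*\|\le H/4$, then by Lemma 2.2, comparing $\hat v$ with $H/2$ identifies the true states $[R,\omega]$. These form the graph of the polynomial $\xi^R(\cdot)$ and so determine $\xi^R$. If $\|v_{\hat\pi}-v^*\|\le H/4$, then $\xi^R$ is the key that $\hat\pi$ is most likely to name at $s^\circ$.

By Lemma 2.4, the probability that the draw is valid and either output is accurate is at most $12/H$. The draw is invalid with probability at most $5H^9J\cdot2k^2e^{-k^2/2}\le1/H$. Averaging over valid draws gives an instance on which the success probability is at most $12/(H-1)\le1/10$. ∎

**Remark 2.5.** Instances of polynomial size give almost the same exponent. Fix $\kappa\in(0,1/4)$ and $\tau\le1$, and take $k=\lceil BH^\kappa\rceil$ and $J=\lceil25/\kappa\rceil$. The average bias of a cell is then at most $H^{-\kappa/2}\sqrt{18\log H}$, whose $J$-th power is below $H^{-10}$ for large $H$. The same proof applies whenever $(T+1)B\le H^{1-2\kappa}$, and now $N=H^{O(1/\kappa)}$.

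## 3. An optimal accelerated method

**Theorem 3.1.** *Let $\tau\ge0$, $h\in[1,H]$, $\epsilon\in(0,H]$ and $\delta\in(0,1/2)$. Algorithm 2 makes $\widetilde O(h)$ calls in one round and then $\widetilde O(H/h)$ further calls. It uses only products of the form $Px$. With probability at least $1-\delta$, it returns $v$ and $\pi$ with $\|v-v^*\|\le\epsilon$ and $\|v_\pi-v^*\|\le\epsilon$.*

The first round converts products into samples. These samples are enough to solve subproblems of horizon $h$, and the same samples serve all $\widetilde O(H/h)$ subproblems.

### 3.1. Samples from products

A *sample list of accuracy $\delta_1$* has one random state for each pair $(s,a)$, whose law is within total variation distance $\delta_1$ of $P_{sa}$. The entries of one list may be dependent.

**Lemma 3.2.** *For $\delta_1\in(0,1/2)$, a sample list of accuracy $\delta_1$ can be computed from $O(\log^{5/2}(|S|/\delta_1))$ nonadaptive products $Px$ with random vectors $x$.*

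### 3.2. Subproblems with a short horizon

Put $\beta=1-1/h$. For a known $\tilde r\in\mathbb R^N$, let

$$
\psi(w)=\operatorname{smax}(\tilde r+\beta Pw),
$$

and let $w^*$ be its fixed point. Call $w$ *feasible* if $w\ge\psi(w)$. Feasibility implies $w\ge w^*$.

The binary expansion of $t$ splits $[0,t)$ into a family $\mathcal D(t)$ of intervals. Each has the form $I=[t_I,t_I+|I|)$, where $|I|$ is a power of two and $2|I|$ divides $t_I$. Algorithm 1 estimates the change in $Pw_t$ over each such interval, using a number of samples proportional to its length.

**Algorithm 1: halving the error.** The input is $\tilde r$, $w_0$, $\Delta>0$ and $\delta_0\in(0,1/2)$. Set

$$
n=\lceil2h\rceil,\qquad\eta=\Delta/h,\qquad\theta=\frac1{100\lceil\log_2n\rceil},\qquad\lambda=\log(4Nn/\delta_0).
$$

Obtain $Pw_0$ from the oracle. For $t=0,\dots,n-1$, do the following, and then return $w_n$.

1. If $t\ge1$, let $I$ be the last interval of $\mathcal D(t)$. Put $f_I=w_{t_I}-w_t$ and $\Delta_I=|I|\eta$. Take $\lceil10|I|\lambda/\theta^2\rceil$ pairs of sample lists not yet used in this run. For each row $(s,a)$, let $\hat g_I(s,a)$ be the average, over its pairs of samples $(s',s'')$, of
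$$
f_I(s')-\frac{\theta\,(f_I(s')-f_I(s''))^2}{4\Delta_I}-\frac{\theta\eta}2 .
$$
2. Set $\hat Q_t=\tilde r+\beta\big(Pw_0-\sum_{I\in\mathcal D(t)}\hat g_I\big)$.
3. Set $w_{t+1}=\max\big\{w_t-\eta,\ \min\{w_t,\operatorname{smax}(\hat Q_t)\}\big\}$.

A run uses one call and $n_0=O\big(h\log^3(2h)\log(Nh/\delta_0)\big)$ sample lists.

**Lemma 3.3.** *Suppose the lists have accuracy $\delta_0/(2Nn_0)$ and are independent of each other and of the input. If $w_0$ is feasible and $w_0\le w^*+\Delta$, then with probability at least $1-\delta_0$ the output is feasible and $w_n\le w^*+\Delta/2$.*

### 3.3. Reusing the samples

Let $\Phi(v)$ be the fixed point $w^*$ for $\tilde r=r+(\gamma-\beta)Pv$. Since $h\le H$, we have $\beta\le\gamma$. Moreover $\Phi(v^*)=v^*$, and

$$
\|\Phi(v)-v^*\|\le\frac{\gamma-\beta}{1-\beta}\|v-v^*\|=\Big(1-\frac hH\Big)\|v-v^*\|.\tag{3.1}
$$

**Algorithm 2: the accelerated method.** Set

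$$
\epsilon_1=\frac\epsilon{2H},\quad\varrho=\frac{\epsilon_1}{2H},\quad n_1=\Big\lceil\frac Hh\log\frac{2H}{\epsilon_1}\Big\rceil,\quad n_2=\Big\lceil\log_2\frac{12H|S|n_1}{\delta\varrho}\Big\rceil,\quad\delta_0=\frac\delta{2n_1n_2}.
$$

1. In one round, produce $n_2$ groups of $n_0$ independent sample lists, with the accuracy required by Lemma 3.3. Set $v^0=0$.
2. For $i=0,\dots,n_1-1$:
   - Obtain $Pv^i$ and form $\tilde r=r+(\gamma-\beta)Pv^i$.
   - Starting from $w=3H$ and $\Delta=6H$, run Algorithm 1 once with each group, halving $\Delta$ after each run.
   - Draw $o_i$ uniformly from $[0,\varrho)$. Round each entry of the result down to the grid $o_i+\varrho\mathbb Z$, and call this $v^{i+1}$.
3. Return $v=v^{n_1}$ and a policy $\pi$ attaining $\operatorname{smax}(r+\gamma Pv)$.

*Proof of Theorem 3.1.* The number of calls follows from Lemma 3.2 and the parameter choices.

Let $\bar v^i$ be the sequence obtained with the same offsets when each $\Phi(\bar v^i)$ is computed exactly before rounding. This sequence is independent of the sample lists. By (3.1),

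$$
\|\bar v^i-v^*\|\le(1-h/H)^iH+\varrho H/h .
$$

Hence $\|\bar v^{n_1}-v^*\|\le\epsilon_1$, and $\|\bar v^i\|\le3H$ for all $i$. The latter bound shows that the constant $3H$ is feasible for each subproblem and that $\Phi(\bar v^i)\ge-3H$.

Consider the $n_2$ runs of Algorithm 1 applied to $\bar v^i$. By Lemma 3.3, except with probability $\delta/(2n_1)$, their result lies between $\Phi(\bar v^i)$ and $\Phi(\bar v^i)+\delta\varrho/(2|S|n_1)$. The offset $o_i$ is independent of $\Phi(\bar v^i)$. So the probability that the grid meets one of these $|S|$ short intervals is at most $\delta/(2n_1)$.

A union bound and induction now give $v^i=\bar v^i$ for all $i$, with probability at least $1-\delta$. On this event $\|v-v^*\|\le\epsilon_1$.

Finally, let $\varphi_\pi$ be the evaluation operator of $\pi$. It agrees with the Bellman operator at $v$, and both are $\gamma$-contractions. Thus $\|v^*-\varphi_\pi(v^*)\|\le2\epsilon_1$, and $\|v_\pi-v^*\|\le2H\epsilon_1=\epsilon$. ∎

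**Remark 3.4.** Steps 2 and 3 take $\widetilde O(NH)$ arithmetic operations outside the oracle, which is the order of the corresponding work in value iteration. Step 1 takes polynomial expected time. If a generative model is available, step 1 can be replaced by $\widetilde O(h)$ samples from each row.

## 4. Conclusion and discussion

The first-order complexity of discounted MDPs, regularized with $\tau\le1$ or unregularized, is $(1-\gamma)^{-1/2}$ up to logarithmic factors. A square-root acceleration of value iteration is possible for every MDP. No choice of convexification, momentum, iterate-based metric or variance reduction can improve the exponent further.

These results count oracle calls and rounds, not running time. The lower bound does not cover an oracle that solves linear systems in $P$, such as exact policy evaluation, and extending it to that oracle is left open. We have not optimized the logarithmic factors. For large $\tau$, the two bounds differ by a further factor of about $\sqrt\tau$.

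## 5. Proofs

### 5.1. Proof of Lemma 2.2

For a valid draw, $|Y_{g,j}-X_{g,j}|\le2/H$. By (2.5), the test state $(g,j,i,b_j)$ vetoes column $i'$ with probability

$$
\le\frac1{Hk}\ \text{ if }b_j=X_{g,j}(i,i'),\qquad\ge\frac1{2k}\ \text{ otherwise}.\tag{5.1}
$$

Call $\xi^{\ell-1}$ the *correct* key in stage $\ell$.

**True claims.** Consider the policy that names $\xi^R$ at $s^\circ$, names the correct key in each stage, and chooses $b_j=X_{g,j}(\xi_j^{\ell-1})$ at each check. At the absorbing states it is uniform.

Start it from $s^\circ$ or from a true claim state. Every check it visits has $\sigma_g=1$, so its signs are permitted by (2.3). It reaches *win* unless a test vetoes the correct key. By (5.1) and (2.2), this has probability at most $RC/(Hk)\le1/20$. Its total regularization cost is at most $L\tau\log|A|$. Its value is therefore at least

$$
\tfrac{19}{20}\gamma^LH-L\tau\log|A|\ \ge\ \tfrac{19}{20}H-L(1+\tau\log|A|)\ \ge\ 0.9H.
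$$

**False claims.** Fix any policy and start from a false claim state. Say that a *slip* occurs when a fingerprint is drawn from an incorrect key and the correct key matches it. At most $R(C+1)$ fingerprints are drawn, so a slip has probability at most $R(C+1)J/p\le1/40$.

Suppose the trajectory reaches *win* without a slip. Then some stage $\ell$ begins at a false claim state and ends at a true one. The last key committed in that stage is correct. It matches the preceding fingerprint, so that fingerprint was also drawn from the correct key. Continuing backwards, all $C$ commitments of the stage are to the correct key.

Every check visited in this stage has $\sigma_g=-1$. At such a check there are two possibilities for a permitted action.

- The agent names an incorrect key. It then commits to that key with probability $1/2$.
- The agent names the correct key. By (2.3) and $\prod_jb_j=1$, some $b_j$ differs from $X_{g,j}(\xi^{\ell-1}_j)$. By (5.1), the correct key is then vetoed with probability at least $\frac1{2J}\cdot\frac1{2k}$.

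So, given the past, the next commitment is to the correct key with probability at most $1-1/(4Jk)$. The probability of reaching *win* is therefore at most

$$
\frac1{40}+Re^{-C/(4Jk)}\le\frac1{20}.
$$

Regularization only lowers values, so $v^*\le H/20$ at false claim states.

**The start state.** Suppose $\pi$ names $\xi^R$ at $s^\circ$ with probability $q$. Any other key leads to a true claim state with probability at most $J/p\le1/40$. Hence $v_\pi(s^\circ)\le(q+1/40+1/20)H$. If $v_\pi(s^\circ)\ge0.65H$, then $q>1/2$. ∎

### 5.2. Proof of Lemma 2.3

Fix the observer's independent randomness and put $D=2kB$. By Gram–Schmidt, we may assume that each functional is either in the span of the earlier ones, or has unit Frobenius norm and is orthogonal to them.

A functional of the first kind gives no information, and we record an independent uniform variable on $[0,1]$ in its place. We pad in the same way if the observer stops early. The resulting *record* consists of the message and a vector in $\mathbb R^D$. It induces the same posterior on $X$ as the original observations.

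Fix $X$ and a possible value of the message, and run the observer as if it had received that value. Each new orthonormal functional of $Z$ is then a fresh standard Gaussian. So each coordinate of the vector has conditional density at most $Hk/\sqrt{2\pi}$. Requiring the actual message to equal the fixed value can only reduce probabilities. The density $F_X$ of the record given $X$, with respect to counting measure times Lebesgue measure, therefore satisfies

$$
F_X\le\big(Hk/\sqrt{2\pi}\big)^D.
$$

Except with probability $2k^2e^{-k^2/2}\le e^{-k}$, all entries of $Y$ lie in $[-1,1]$. The vector then lies in $[-k,k]^D$. The set of such records has measure at most $M=(k+1)^D(2k)^D$.

Let $F$ be the marginal density of the record. The probability that the record lies in this set and has $F<e^{-k}/M$ is at most $e^{-k}$.

Outside these two exceptional events, the ratio of the posterior of $X$ to its uniform prior is everywhere at most

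$$
e^kM\big(Hk/\sqrt{2\pi}\big)^D\le e^kH^{4D},
$$

where we used $k+1\le H$. The relative entropy of the posterior is thus at most $k+4D\log H\le9kB\log H$.

Relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals. By Pinsker's inequality, the marginal at cell $(i,i')$ contributes at least $m(i,i')^2/2$. The bound follows. ∎

### 5.3. Proof of Lemma 2.4

**Reduction to the tables.** Fix the coins of the algorithm, including those used to simulate samples from rows that it knows. We regard the samples from the test rows as arriving in round $0$. Each table governs $2k$ rows with $k+1$ outcomes each, so its samples form a message as in Lemma 2.3.

By (2.5), the answer to a call $(x,y)$ is determined by $\xi^0$ and by the vectors $Y_{g,j}\tilde x$ and $Y_{g,j}^{\mathsf T}\tilde y$ for all $g,j$. Here

$$
\tilde x_{i'}=x_{(g,j,i')}-x_{(g,j,0)},\qquad\tilde y_i=y_{(g,j,i,1)}-y_{(g,j,i,-1)},
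$$

with $y$ evaluated at the permitted action. We reveal all these vectors to the algorithm. Each call then reads $2k$ linear functionals of each table, which we record as in Section 5.2.

**A delayed experiment.** Let $\mathbb P$ be the joint law of the keys and the transcript. Define a second law $\mathbb Q$ as follows. The keys are drawn as before, but all tables are initially independent and uniform. Just before round $\ell$, for each $\ell\le T$, the pairs $(X,Z)$ of stage $\ell$ are redrawn. They are drawn from their conditional law given their records so far and the constraints (2.3).

Under $\mathbb Q$, the transcript through round $t$ uses only the keys $\xi^0,\dots,\xi^t$. In particular, the whole transcript is independent of $\xi^R$. The guess is therefore correct with $\mathbb Q$-probability $k^{-2J}\le H^{-10}$.

**The likelihood ratio.** Let $m^t_{g,j}$ be the posterior mean of $X_{g,j}$ under the uniform prior, given its own questions and answers through round $t$. For a check $g$ in stage $\ell$, put

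$$
\Lambda_g^t=1+\sigma_g\prod_{j=1}^Jm^t_{g,j}\big(\xi^{\ell-1}_j\big).
$$

The Gaussian noise has full support, so every sign matrix has positive posterior probability. Hence $\Lambda^t_g>0$, and the conditioning that defines $\mathbb Q$ is legitimate.

Given the keys, the density of a transcript is a product over checks. The factor for $g$ is the density of its answers to the questions that the transcript puts to it. Let $F_g^t$ denote this factor through round $t$ when the tables are independent and uniform. In that case the $J$ tables of $g$ remain independent given their records.

Constraint (2.3) multiplies the uniform prior by $1+\sigma_g\prod_jX_{g,j}(\xi^{\ell-1}_j)$. The factor under $\mathbb P$ is therefore $F_g^t\Lambda_g^t$. Under $\mathbb Q$, the factor through round $T$ is

$$
F_g^{\ell-1}\cdot\frac{F_g^T\Lambda_g^T}{F_g^{\ell-1}\Lambda_g^{\ell-1}} .
$$

Writing $\ell(g)$ for the stage of $g$, we obtain

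$$
\frac{d\mathbb P}{d\mathbb Q}=\prod_g\Lambda_g^{\ell(g)-1}.
$$

Since $\prod_g(1-a_g)\ge1-\sum_ga_g$ for $a_g\in[0,1]$, it follows that

$$
\mathrm{TV}(\mathbb P,\mathbb Q)=\mathbb E_{\mathbb Q}\Big(1-\frac{d\mathbb P}{d\mathbb Q}\Big)_+\le\sum_g\mathbb E_{\mathbb Q}\prod_{j=1}^J\Big|m_{g,j}^{\ell(g)-1}\big(\xi_j^{\ell(g)-1}\big)\Big|.\tag{5.2}
$$

**Bounding one term.** Fix $g$ in stage $\ell$. Under $\mathbb Q$, the matrices $m^{\ell-1}_{g,j}$ are independent of $\xi^{\ell-1}$. For $\ell=1$, they depend only on samples from uniform tables. For $\ell\ge2$, the questions through round $\ell-1$ are determined by the transcript through round $\ell-2$, which does not use $\xi^{\ell-1}$. The answers come from tables that have not yet been redrawn.

The cells of $\xi^{\ell-1}$ are independent and uniform. Averaging over them bounds the term for $g$ in (5.2) by

$$
\mathbb E_{\mathbb Q}\prod_{j=1}^J\frac{\|m^{\ell-1}_{g,j}\|_F}k .
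$$

Through round $\ell-1$, each table of $g$ is observed as in Lemma 2.3. The keys, the other tables and the coins used for redrawing serve as the independent randomness. Each factor is therefore at most $1/2$ except with probability $2e^{-k}$, and it is always at most $1$. Summing over checks gives

$$
\mathrm{TV}(\mathbb P,\mathbb Q)\le5H^9\big(2^{-J}+2Je^{-k}\big)\le5H^9\big(H^{-10}+2JH^{-72}\big).
$$

Adding $H^{-10}$ gives at most $6/H$. ∎

### 5.4. Proof of Lemma 3.2

We describe one trial, with an integer parameter $d\ge1$ and $M=2^{d/2}$.

For each state $s'$, draw an independent unit-rate Poisson process on $(0,M]$. Give each point $\Gamma$ an independent uniform sign vector $e_\Gamma\in\{\pm1\}^d$. Query the $d$ vectors whose entries at $s'$ are the coordinates of $\sum_\Gamma e_\Gamma/\Gamma$, summed over the points of $s'$.

Fix a row $q$ of $P$. Its answer is

$$
W=\sum_\Gamma e_\Gamma/t_\Gamma,
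$$

where $t_\Gamma=\Gamma/q_{s'}$ for a point of $s'$, and $t_\Gamma=\infty$ if $q_{s'}=0$. Draw $U$ uniformly from $[-1,1]^d$. If some points have $e_\Gamma=\operatorname{sign}(W+U)$, choose one uniformly and return its state. Otherwise the trial fails.

**An ideal trial.** Consider the trial that uses only the points with $t_\Gamma\le M$, both in $W$ and in the search for a match. Their values $t_\Gamma$ form a unit-rate Poisson process on $(0,M]$. Their states are independent samples from $q$, independent of these values and of the signs. The choice of a point does not involve the states. So, conditional on success, the ideal trial returns an exact sample from $q$.

Put $\vartheta=1/(\sqrt{2d}+1)$. With probability $\vartheta/e$, there is exactly one value $t_\Gamma$ in $(0,1]$ and it is at most $\vartheta$.

Independently, each coordinate of the contribution of the values above $1$ has second moment at most $\int_1^\infty t^{-2}dt=1$. With probability at least $1/2$, all $d$ of these coordinates are below $\sqrt{2d}$ in absolute value. On both events, the first point determines $\operatorname{sign}(W+U)$. The ideal trial therefore succeeds with probability at least $\vartheta/(2e)\ge1/(14\sqrt d)$.

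**Comparison with the actual trial.** The omitted points contribute to each coordinate of $W$ a term with second moment at most $1/M$. Because $U$ is uniform, they change the sign vector with probability at most $d/\sqrt M$.

The ideal sign vector is independent of the omitted points. It matches one of them with probability at most $|S|M2^{-d}$. The two trials therefore agree except with probability $(d+|S|)2^{-d/4}$.

Take $d$ to be a large enough multiple of $\log(|S|/\delta_1)$. Run $\lceil14\sqrt d\log(2/\delta_1)\rceil$ independent trials, and use the first success for each row, or an arbitrary state if there is none. The total variation error is at most $\delta_1$. The same query vectors serve all rows. ∎

### 5.5. Proof of Lemma 3.3

**The estimates.** Step 3 ensures $0\le w_t-w_{t+1}\le\eta$, so $0\le f_I\le\Delta_I$. The function $f_I$ is determined before the lists for $I$ are used.

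Fix a row, and let $\sigma^2$ be the variance of $f_I$ under $P_{sa}$. With exact samples, the variable

$$
f_I(s')-\frac{\theta\,(f_I(s')-f_I(s''))^2}{4\Delta_I}
$$

has mean $P_{sa}f_I-\theta\sigma^2/(2\Delta_I)$. Its variance is at most $3\sigma^2$, and it deviates from its mean by at most $2\Delta_I$.

Let $\nu\ge10|I|\lambda/\theta^2$ be the number of pairs. By Bernstein's inequality, except with probability $2e^{-\lambda}$, the average deviates from the mean by at most

$$
\sqrt{\frac{6\sigma^2\lambda}\nu}+\frac{4\Delta_I\lambda}{3\nu}\le\frac{\theta\sigma^2}{2\Delta_I}+\frac{5\Delta_I\lambda}{\theta\nu}\le\frac{\theta\sigma^2}{2\Delta_I}+\frac{\theta\eta}2 .
$$

Take a union bound over rows and intervals, and add the total variation errors of the lists. No independence between rows is needed. With probability at least $1-\delta_0$,

$$
0\le P_{sa}f_I-\hat g_I(s,a)\le\theta\Big(\eta+\frac{\operatorname{Var}_{P_{sa}}(f_I)}{\Delta_I}\Big)\quad\text{for all }s,a,I.\tag{5.3}
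$$

The rest of the proof is deterministic on this event.

**Feasibility.** Put $Q_t=\tilde r+\beta Pw_t$. Since $w_t=w_0-\sum_{I\in\mathcal D(t)}f_I$, (5.3) gives $\hat Q_t\ge Q_t$. If $w_t$ is feasible, then

$$
w_{t+1}\ge\min\{w_t,\operatorname{smax}(\hat Q_t)\}\ge\psi(w_t)\ge\psi(w_{t+1}).
$$

So all iterates are feasible.

**The error recursion.** Let $\pi_t$ attain $\operatorname{smax}(\hat Q_t)$. Call $s$ *clipped* at time $t$ if $\operatorname{smax}(\hat Q_t)_s<w_t(s)-\eta$. Define a substochastic matrix $M_t$ and vectors $c_t,b_t$ as follows. At a clipped state, the row of $M_t$ is that of the identity, and $c_t(s)=b_t(s)=0$. At any other state,

$$
M_t(s,\cdot)=\beta\sum_a\pi_{t,sa}P_{sa},\qquad b_t(s)=\sum_a\pi_{t,sa}(\hat Q_t-Q_t)_{sa},
$$

$$
c_t(s)=\sum_a\pi_{t,sa}\tilde r_{sa}-\tau\,\mathrm{KL}(\pi_{t,s}\|\mathrm{unif}).
$$

Write $z_t(w)=w-c_t-M_tw$. At unclipped states, $\operatorname{smax}(\hat Q_t)=c_t+M_tw_t+b_t$. Hence

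$$
z_t(w)\ge0\ \text{ for every feasible }w,\qquad z_t(w_t)\le\eta+b_t.\tag{5.4}
$$

Put $e_t=w_t-w^*-\beta^t\Delta$. We claim that $e_{t+1}\le M_te_t+b_t$. At an unclipped state, this follows from $w_{t+1}\le c_t+M_tw_t+b_t$ and $z_t(w^*)\ge0$. At a clipped state, it follows from $w_{t+1}=w_t-\eta$ and $\eta=(1-\beta)\Delta$.

Fix a state $s_0$. Let $\mu_n$ be the point mass at $s_0$, viewed as a row vector, and put $\mu_t=\mu_{t+1}M_t$. These are subprobability vectors. Since $e_0\le0$,

$$
w_n(s_0)-w^*(s_0)\le\beta^n\Delta+\mathcal E,\qquad\mathcal E=\sum_{t<n}\mu_{t+1}b_t.\tag{5.5}
$$

**The accumulated variance.** Let $V_t(f)=M_tf^2-(M_tf)^2\ge0$. At an unclipped state, $V_t(f)$ is at least $\beta\sum_a\pi_{t,sa}\operatorname{Var}_{P_{sa}}(f)$. So (5.3) gives

$$
b_t\le\theta\sum_{I\in\mathcal D(t)}\big(\eta+V_t(f_I)/\Delta_I\big).\tag{5.6}
$$

Fix $I$. It belongs to $\mathcal D(t)$ exactly for $t$ in

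$$
I^+=[t_I+|I|,\ t_I+2|I|)\cap[0,n).
$$

By (5.4), $f_I-M_tf_I=z_t(w_{t_I})-z_t(w_{t_I+|I|})\le z_t(w_{t_I})$, and the right side is nonnegative. Therefore

$$
V_t(f_I)=M_tf_I^2-f_I^2+(f_I+M_tf_I)(f_I-M_tf_I)\le M_tf_I^2-f_I^2+2\Delta_I\,z_t(w_{t_I}).
$$

Put $d_t=w_{t_I}-w_t$. For $t_I\le t\le\min\{n,t_I+2|I|\}$, this vector is nondecreasing in $t$ and lies in $[0,2\Delta_I]$. By (5.4),

$$
z_t(w_{t_I})=z_t(w_t)+d_t-M_td_t\le\eta+b_t+d_t-M_td_t.
$$

After applying $\mu_{t+1}$, two sums telescope:

$$
\sum_{t\in I^+}\mu_{t+1}(M_tf_I^2-f_I^2)\le\Delta_I^2,
$$

$$
\sum_{t\in I^+}\mu_{t+1}(d_t-M_td_t)\le\sum_{t\in I^+}(\mu_{t+1}d_{t+1}-\mu_td_t)\le2\Delta_I.
$$

Together with $|I^+|\eta\le\Delta_I$, these bounds yield

$$
\sum_{t\in I^+}\frac{\mu_{t+1}V_t(f_I)}{\Delta_I}\le7\Delta_I+2\sum_{t\in I^+}\mu_{t+1}b_t.
$$

The intervals $I$ of a given length are disjoint, and so are their sets $I^+$. There are at most $\lceil\log_2n\rceil$ lengths. Summing (5.6) and using $n\eta\le3\Delta$, we get

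$$
\mathcal E\le\theta\lceil\log_2n\rceil\,(8n\eta+2\mathcal E)\le\frac{24\Delta+2\mathcal E}{100}.
$$

Thus $\mathcal E<\Delta/4$. Since $\beta^n\le e^{-2}<1/4$, (5.5) proves the lemma. ∎
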